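# Non-reconstruction implies polynomial-time sampling for random colourings and other sparse random constraint models

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ and every $d$ below the exact reconstruction threshold of the Poisson Galton–Watson tree, we sample a nearly uniform $k$-colouring of $G(n,d/n)$ in polynomial time. The same holds for the Potts antiferromagnet, random NAE-SAT, diluted $r$-spin glasses and the posterior of the symmetric stochastic block model. The proof uses non-reconstruction only qualitatively, so the value of the threshold need not be known.

## 1. Introduction

Efthymiou [E14] showed that the reconstruction threshold for colourings of well-concentrated Galton–Watson trees is at $k\sim d/\log d$. The main motivation for such results is the prediction [K+, AC] that this threshold on the tree governs how far efficient algorithms reach on the random graph. We prove the algorithmic half of this prediction, at the exact threshold.

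### 1.1 Models

Fix $k,r\ge2$ and a finite set $\Psi$ of functions $\mathbb Z_k^r\to[0,\infty)$, closed under permuting arguments. We assume:

* **(H1)** There is $\theta\in(-1,1)$ such that, for all $\psi\in\Psi$ and $i\ne j$, the average of $\psi$ over the other $r-2$ arguments is $1+\theta(k\mathbf 1\{\sigma_i-\sigma_j=b\}-1)$ for some $b=b(\psi,i,j)$.
* **(H2)** If $r\ge3$, then $\Psi$ is closed under adding a constant to any one argument ("random literals").

By (H1), $\psi$ has average $1$ when any one argument is fixed. The main examples are:

* **(a)** proper $k$-colourings, $k\ge3$: $\psi=\frac{k}{k-1}\mathbf 1\{\sigma_1\ne\sigma_2\}$ and $\theta=-\frac1{k-1}$;
* **(b)** the Potts antiferromagnet: $\psi\propto e^{-\beta\mathbf 1\{\sigma_1=\sigma_2\}}$ with $0<\beta<\infty$;
* **(c)** NAE-$r$-SAT, $r\ge3$: here $k=2$ and $\theta=-1/(2^{r-1}-1)$;
* **(d)** the diluted $r$-spin glass (Max-XORSAT), $r\ge3$: here $k=2$, $\psi=1\pm\tanh(\beta)(-1)^{\sigma_1+\dots+\sigma_r}$ and $\theta=0$.

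A *potential constraint* $e$ is an $r$-subset of the variables $[n]$ together with a function $\psi_e\in\Psi$ on it. The *random instance* $G$ contains each potential constraint independently with probability
$$p=\frac{d\,(r-1)!}{|\Psi|\,n^{r-1}}.$$
In (a) and (b) this is $G(n,d/n)$. The Gibbs measure is $\mu_G\propto\psi_G:=\prod_{e\in G}\psi_e$. In the *planted instance*, one draws $\sigma$ uniformly and includes each $e$ independently with probability $p\psi_e(\sigma)$.

In the *broadcast tree*, the root has a uniform spin, and each variable has Poisson$(d)$ child constraints with uniform types in $\Psi$. A child constraint of type $\psi$, below a variable of spin $a$, has $r-1$ new variables whose spins have density $\psi(a,\cdot)$ with respect to the uniform law.

Let $X_h(a)$ be $k$ times the posterior probability that the root has spin $a$, given the tree, the types and the spins at depth $h$. Put $Y_h=\max_a|X_h(a)-1|$. The *reconstruction threshold* is
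$$d_{\rm rec}=\sup\{d:\ \mathbb EY_h\to0\}.$$

### 1.2 Results

**Theorem 1.** In each of the models (a)–(d), fix $d<d_{\rm rec}$ and $A>0$. There is a randomized polynomial-time algorithm whose output, with probability $1-o(1)$ over the random instance $G$, is within total variation distance $n^{-A}$ of $\mu_G$.

**Theorem 2.** Assume (H1) and (H2), and fix $d<d_{\rm rec}$ and $A>0$. There is a randomized polynomial-time algorithm that, given a planted instance $G$, samples the posterior of $\sigma$ with expected total variation error at most $n^{-A}$ for large $n$.

Theorem 2 covers the symmetric stochastic block model, assortative or not. Running time counts arithmetic operations. For rational parameters, all numbers involved have polynomially many bits.

### 1.3 Previous results

Efthymiou [E16] sampled colourings of $G(n,d/n)$ for $k\ge(1+o_d(1))d$. Li and Yang [LY] and Schiller [Sc] reached the same range with Glauber dynamics.

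The best previous result is due to Galanis and Zhang [GZ]. They sample in expected time $n^{8/5}$ when $d$ is sufficiently large and $k\ge d/\log d$, and they outline an adaptation to NAE-$r$-SAT for large $r$. Their analysis uses the very fast decay of correlations available for large $k$. Their range is $d\le k(\log k+\log\log k+o(1))$, whereas Sly [Sl] proved
$$k(\log k+\log\log k+1-\log2+o(1))\le d_{\rm rec}\le k(\log k+\log\log k+1+o(1)).$$
Theorem 1 reaches $d_{\rm rec}$ itself, for every $k\ge3$. For large $k$ the additional range appears to be new even for *finding* one colouring. For $k=3$, the preprint [O] gives $d_{\rm rec}=4$.

For spin glasses with three or more interacting spins, Jordan, Nguyen and Zhou [JNZ] reach the reconstruction threshold with a quantum algorithm, and note that they know no matching classical theorem. A classical sampler is conjectured in [A+, Conjecture 6.7]. Theorem 1(d) gives one for Poisson degrees. Among dense models, the Sherrington–Kirkpatrick model can be sampled up to criticality, while known samplers for spherical $r$-spin models stop short of the predicted threshold [DHMR, HMRW].

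We prove no hardness above $d_{\rm rec}$, and we do not treat prescribed degrees. Our algorithm updates blocks of $n^{o(1)}$ variables, and its running-time exponent is much larger than that of [GZ].

### 1.4 Idea of the proof

As in Efthymiou's samplers, we build the instance gradually. After inserting each variable we run a block dynamics. The difficulty is that neighbourhoods stop being trees long before tree estimates give the required precision.

We therefore measure the slowly relaxing part of each Fourier character by a resolvent norm, in the style of Kipnis and Varadhan [KV], and prove a cavity recursion for these norms. Deleting a variable either moves one point of the character's support or, barring rare coincidences, enlarges the support. Moving a point contracts by the Kesten–Stigum factor $\lambda<1$. Characters with large support are negligible by non-reconstruction. Each step uses fresh randomness, so the recursion can be iterated far beyond the diameter of the graph.

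The use of the planted model follows [AC]. Analysing annealing without worst-case mixing is in the spirit of [HMRW].

## 2. Notation and the algorithm

Constants $C,c>0$ depend only on $\Psi$ and $d$. *Negligible* means $n^{-\omega(1)}$. We write $\langle\cdot\rangle$ for the uniform average over spins. Set
$$\ell=\lceil\sqrt{\log n}\rceil,\qquad s=\lceil\log\log n\rceil,\qquad R=1+(s+1)\ell,$$
$$M=n^{6A+12},\qquad L=\lceil C_1\log n\rceil,\qquad N=\lceil n^{C_2}\rceil,$$
where $C_1,C_2$ are chosen later and may depend on $A$.

**Likelihoods.** For $V\subseteq[n]$, let $Q_V$ and $P_V$ be the laws of the random and planted instances on $V$, with the same $p$. Put $\bar p=p/(1-p)$. For an instance $H$ on $V$, let $\xi_e=1$ if $e\in H$ and $\xi_e=-\bar p$ otherwise. Under $Q_V$ these variables are independent, with
$$\mathbb E\xi_e=0,\qquad \mathbb E\xi_e^2=\bar p,\qquad \mathbb E|\xi_e|=2p.$$
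Taking the product over all potential constraints on $V$, define
$$\Lambda_H=\prod_e\bigl(1+\xi_e(\psi_e-1)\bigr),\qquad Z_H=\langle\Lambda_H\rangle .$$
Then $P_V(H)=Z_HQ_V(H)$, and the posterior is $\pi_H\propto\Lambda_H$. Let $E_B$ denote conditional expectation under $\pi_H$ given the spins *outside* $B$, set to $0$ where undefined.

**Geometry.** Two variables are adjacent if they share a constraint of $H$. Trees, cycles and cycle rank refer to the variable–constraint incidence graph.

* $H-u$ is obtained by deleting $u$ and its constraints.
* $H(v,h)$ consists of $v$ and all constraints containing a variable at distance $<h$ from $v$, together with their variables.
* $B_H(I)$ is the set of variables at distance $<R$ from the set $I$.

If all degrees are at most $\log n$, then balls of radius $O(R)$ have size $n^{o(1)}$.

**Deleting a variable.** For $\gamma\in\mathbb Z_k^V$, let $\chi_\gamma(\sigma)=\exp(2\pi i\,\gamma\cdot\sigma/k)$. Write $\psi=\sum_\alpha\hat\psi(\alpha)\chi_\alpha$. Then $|\hat\psi|\le\hat\psi(0)=1$. By (H1), all coefficients with support of size one vanish. Those with support of size two vanish unless the two entries sum to zero, in which case they have modulus $|\theta|$.

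Fix $u\in V$. A *selection at $u$* is a family $\eta=(\eta_e)$, indexed by the potential constraints containing $u$, where $\eta_e\in\mathbb Z_k^V$ is supported on the variables of $e$. Put $T=T(\eta)=\{e:\eta_e\ne0\}$ and $\xi_T=\prod_{e\in T}\xi_e$. Let $\gamma*\eta$ be the restriction of $\gamma+\sum_e\eta_e$ to $V\setminus u$.

Let $F_\gamma$ be the average over $\sigma_u$ of $\chi_\gamma\prod_{e\ni u}(1+\xi_e(\psi_e-1))$. Expanding gives
$$F_\gamma=\sum_\eta \xi_T\,c_{\gamma,\eta}\,\chi_{\gamma*\eta},\qquad c_{\gamma,\eta}=\mathbf 1\Bigl\{\gamma_u+\sum_e\eta_{e,u}=0\Bigr\}\prod_{e\in T}\hat\psi_e(\eta_e).\tag{1}$$
Put $\nu=\pi_{H-u}$ and $z=Z_H/Z_{H-u}$. Every $\phi$ not depending on $\sigma_u$ satisfies
$$z\,\pi_H(\chi_\gamma\phi)=\nu(F_\gamma\phi).\tag{2}$$
Let $\tilde{\mathbb E}$ denote expectation when $H-u\sim P_{V\setminus u}$ and the constraints at $u$ are added independently with probability $p$. Then
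$$\mathbb E_{P_V}[\,\cdot\,]=\tilde{\mathbb E}[z\,\cdot\,].\tag{3}$$

**Choosing blocks.** The procedure $\mathrm{Explore}(H,\gamma,t)$ returns a random set of variables. Let $S=\operatorname{supp}\gamma$.

1. If $t=0$ or $\gamma=0$, return $S$. Otherwise, return $S$ with probability $1/3$.
2. In the remaining case, choose $u\in S$ and $\gamma'\in\{\gamma,0\}$ uniformly. Choose a selection $\eta$ at $u$ with probability $2^{|T|}|\xi_T|/\Gamma$. Return $\{u\}\cup\mathrm{Explore}(H-u,\gamma'*\eta,t-1)$.

The law of $\eta$ is a product measure, with normalization
$$\Gamma=\prod_{e\ni u}\bigl(1+2(k^r-1)|\xi_e|\bigr)\le C^{1+\deg u}.$$

**The sampler.** Let $G_m$ be the restriction of $G$ to $[m]$, and let $m_0=\lceil2\sqrt n\rceil$. To *update* a block is to resample its spins from $\pi_H$, given all other spins.

1. Sample $\pi_{G_{m_0}}$ by updating all its variables.
2. For $m=m_0+1,\dots,n$, put $H=G_m$ and update $B_H(m)$. Then repeat $N$ times: draw $I=\mathrm{Explore}(H,\mathbf 1_m,L+1)$ and update $B_H(I)$.

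An update aborts if the conditional law is undefined, or if the constraints meeting the block have cycle rank greater than $r\log n$.

Each update takes polynomial time. Indeed,
$$\Lambda_H=\prod_{\text{all }e}\frac{1-p\psi_e}{1-p}\cdot\prod_{e\in H}\frac{(1-p)\psi_e}{1-p\psi_e},$$
and the first product depends only on how often each spin is used. Enumerate the spins of at most $r\log n$ variables meeting all cycles. Then use dynamic programming on the remaining forest, recording the spin counts.

## 3. Concentration on the tree

From now on $d<d_{\rm rec}$. The second-moment expansion below is standard; compare [Sl]. Amplification to strong tail bounds appears in related settings in [MSW, GZ].

**Lemma 3.** We have $\lambda:=d(r-1)\theta^2<1$. Moreover, there is $c_0>0$ such that, for all large $h$, every broadcast tree of mean $d'\le d$ satisfies $\mathbb P(Y_h>e^{-c_0h})\le e^{-h^8}$.

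*Proof.* By thinning, $X_h$ for a smaller mean is a conditional expectation of $X_h$ for a larger mean. So all moments of $Y_h$ increase with the mean, and it suffices to bound them at $d$.

*Second moment.* Put $m=m_h=\mathbb E\langle(X_h-1)^2\rangle$, so that $m_h\to0$. Let $\mathbb E_0$ refer to the modified tree in which the root's children have independent uniform spins. Their posteriors $X^{e,i}$ are then independent copies of $X_h$. For each constraint $e$ at the root, put
$$1+U_e(a)=\Bigl\langle\psi_e(a,b_2,\dots,b_r)\prod_{i=2}^rX^{e,i}(b_i)\Bigr\rangle_b,\qquad W=\prod_e(1+U_e).$$
By Bayes' rule, $X_{h+1}=W/\langle W\rangle$, and the true law of the observations has density $\langle W\rangle$ with respect to the modified one. Hence
$$m_{h+1}=\mathbb E_0\bigl[\langle(W-\langle W\rangle)^2\rangle/\langle W\rangle\bigr].\tag{4}$$
Expand $U=U_e$ multilinearly in the independent centred functions $X^{e,i}-1$. By (H1),
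$$\mathbb E_0U=0,\qquad d\,\mathbb E_0\langle U^2\rangle=\lambda m+O(m^2),\qquad \mathbb E_0\langle U\rangle^2=O(m^2).$$
Also $\mathbb E_0W(a)=1$ and $\mathbb E_0W(a)W(b)=\exp(d\,\mathbb E_0U(a)U(b))$. Therefore
$$\mathbb E_0\langle(W-\langle W\rangle)^2\rangle=\lambda m+O(m^2),\qquad \mathbb E_0(\langle W\rangle-1)^2=O(m^2).$$
The event $\langle W\rangle<1-m^{1/4}$ has probability $O(m^{3/2})$, and on it the integrand in (4) is at most $k^2$. Thus $m_{h+1}\le\lambda m+O(m^{5/4})$.

For the converse (the Kesten–Stigum bound), let $\Sigma=\sum_eU_e$. Campbell's formula gives
$$\mathbb E_0\langle(W-\langle W\rangle)\Sigma\rangle=d\,\mathbb E_0\langle(U-\langle U\rangle)^2\rangle\ge\lambda m,\qquad \mathbb E_0[\langle W\rangle\langle\Sigma^2\rangle]=\lambda m+O(m^{3/2}).$$
If $\lambda>0$, Cauchy–Schwarz in (4) shows that all $m_h$ are positive and that $m_{h+1}\ge(\lambda-o(1))m_h$. Hence $\lambda\le1$. Applying this to a slightly larger $d$ gives $\lambda<1$. So $m_h$ decays exponentially.

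*Higher moments.* Let $D$ be the number of constraints at the root. Let $y_1\ge y_2$ be the two largest values of $\max_a|X^{e,i}(a)-1|$, taken to be zero if absent.

If $rDy_2\le1/4$, replacing every child posterior except the most biased one by $1$ changes each $W(a)$ by a factor $1+O(Dy_2)$. After this replacement, (H1) gives $\langle W\rangle=1$ and $\max|W-1|=|\theta|y_1$. Since always $Y_{h+1}\le k$, in all cases
$$Y_{h+1}\le|\theta|y_1+CDy_2.$$
Under the true law, given $D$, any two child posteriors have density at most $k^2$ with respect to independent copies of $X_h$. Therefore
$$\mathbb Ey_1^q\le C\,\mathbb EY_h^q,\qquad \mathbb E(Dy_2)^q\le C\,\mathbb ED^{q+2}\,(\mathbb EY_h^{q/2})^2.$$
So there are $\rho_0<1$ and a power of two $q_0$ such that
$$\|Y_{h+1}\|_q\le\rho_0\|Y_h\|_q+Cq\|Y_h\|_{q/2}\qquad(q\ge q_0).$$
By the second-moment bound, we can choose $\rho\in(\rho_0,1)$ so that $\alpha_q:=\sup_h\rho^{-h}\|Y_h\|_q$ is finite for $q=q_0$. The last display gives $\alpha_q\le\max(k,Cq\alpha_{q/2})$, so $\alpha_q\le\exp(C\log^2q)$ along powers of two. Take such a $q\in[h^8,2h^8)$. For large $h$,
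$$\mathbb P(Y_h>\rho^{h/2})\le(\alpha_q\rho^{h/2})^q\le e^{-h^8}.\qquad\square$$

## 4. Local structure of planted instances

Put $\varepsilon=e^{-c_0(\ell-1)}$ and $\delta=e^{-\log^3n}$. Call $v$ *tree-like* if $H(v,R)$ is a tree.

An instance $H$ on $V$ is **tame** if:

* all degrees are at most $\log n$;
* each $H(v,R)$ has cycle rank at most $s$;
* at most $n^{1/10}$ variables are not tree-like.

A configuration $\sigma$ is **good** for $H$ if:

* it is *balanced*, meaning that each spin is used $|V|/k\pm n^{2/3}$ times;
* whenever $H'$ is $H$ or some $H-x$, $\ell-1\le h\le R$, and $H'(y,h)$ is a tree with at most $n^{1/4}$ variables, the value of $Y_h$ computed from this tree and $\sigma$ is at most $\varepsilon$.

Finally, $H$ is **nice** if it is tame, $Z_H>0$, and $\pi_H(\text{not good})\le\delta$.

For balanced $\sigma$, (H1) gives
$$\sum_{e\ni v}p\,\psi_e(\sigma)=d_V+O(n^{-1/3}),\qquad d_V:=d(|V|/n)^{r-1}.\tag{5}$$
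This remains true if $\psi_e$ is replaced by $1$, or if up to $n^{1/4}$ variables are changed or discarded. Taking logarithms, we obtain the following.

**(∗)** Suppose $H$ is tame, $|B|=n^{o(1)}$, and $\sigma$ agrees with a balanced configuration outside $B$. Then the absent constraints meeting $B$ contribute a factor $1+O(n^{-1/4})$ to $\Lambda_H(\sigma)$.

**Lemma 4.** Uniformly in $V$, an instance $H\sim P_V$ is nice except with negligible probability.

*Proof.* Given $\sigma$, the constraints are independent and have probabilities at most $Cp$. The degree bound follows.

The expected number of connected subgraphs of the incidence graph with $O(sR)$ nodes and cycle rank $j\le s+1$ is at most $n^{1-j+o(1)}$, because $sR\log(sR)=o(\log n)$. If some $H(v,R)$ has rank greater than $s$, a breadth-first tree exhibits such a subgraph with $j=s+1$. This has negligible probability.

Taking $j=1$, the expected number of cycles of length $O(R)$ is $\mu=n^{o(1)}$. The probability of finding $t=\lceil n^{1/20}\rceil$ disjoint ones is at most $\mu^t/t!$. Every variable that is not tree-like lies within distance $O(R)$ of a maximal disjoint family of such cycles. This proves tameness.

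Now fix an ordered rooted tree of height at most $h$, with types and spins. Suppose it has $t\le n^{1/4}$ variables, of which $i$ have depth $<h$, and that variable $v$ has $D_v$ child constraints. Order $H(y,h)$ at random. By (5), the probability that $\sigma$ is balanced and $H(y,h)$ is this tree is at most
$$|V|^{t-1}k^{-t}\prod_v\frac1{D_v!}\prod_e\frac{p\psi_e}{(r-1)!}\cdot e^{-d_Vi+o(1)}.$$
This is $1+o(1)$ times its probability as a broadcast tree of mean $d_V\le d$. The same bound applies to $H-x\sim P_{V\setminus x}$. By Lemma 3, Hoeffding's inequality and a union bound, $\sigma$ fails to be good with probability at most $e^{-c\log^4n}$. Since $\pi_H$ is the law of $\sigma$ given $H$, Markov's inequality finishes the proof. $\square$

**Lemma 5.** Let $H$ be nice, $|V|\ge\sqrt n$, $u\in V$ and $1\le j\le(r+1)\log n$. Form $\gamma$ by placing prescribed nonzero entries at $u$ and at $j-1$ other distinct, uniformly random variables. Let $S=\operatorname{supp}\gamma$. Then
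$$\mathbb E_S\,\pi_H|E_{B_H(S)}\chi_\gamma|^2\le C\varepsilon^{j-1}+\delta .$$
In particular, the same bound holds for $\mathbb E_S|\pi_H(\chi_\gamma)|^2$.

*Proof.* Call $v\in S\setminus u$ *free* if it is tree-like and at distance greater than $2R$ from the rest of $S$. Suppose $i$ variables are free, and let $B$ be the union of their blocks $B_H(v)$. By Jensen's inequality, it suffices to bound $E_B\chi_\gamma$.

Fix a good $\sigma$ in the support of $\pi_H$. For free $v$, let $\mu_v$ be the conditional law on $B_H(v)$ given $\sigma$ elsewhere. By goodness and (∗), every nontrivial character of the spin at $v$ has $\mu_v$-mean at most $2\varepsilon$ in modulus.

The conditional law on $B$ is proportional to $\prod_v\mu_v\prod_e(1+\Delta_e)$. Here $e$ ranges over the potential constraints meeting at least two of the blocks, all of which are absent. Each $\Delta_e$ is $O(p)$ and depends on at most $r$ blocks, and $\sum_e\max|\Delta_e|\le n^{-1+o(1)}$.

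Expand the product over $e$. A term containing $t$ factors $\Delta_e$ leaves at least $i-rt$ blocks untouched. Hence
$$|E_B\chi_\gamma(\sigma)|\le(1+o(1))(2\varepsilon)^i\prod_e\bigl(1+(2\varepsilon)^{-r}\max|\Delta_e|\bigr)\le2(2\varepsilon)^i.$$

Now expose the points of $S$ in order, starting with $u$. Call a later point *bad* if it is not tree-like or is within distance $4R$ of an earlier point. Each point is bad with conditional probability at most $n^{-1/3}$.

A point of $S\setminus u$ that is neither bad nor free is within distance $2R$ of a bad point, and no two such points share this bad point. So if $x$ points are bad, then $i\ge j-1-2x$. It follows that
$$\mathbb E_S(2\varepsilon)^{2i}\le(2\varepsilon)^{2(j-1)}\bigl(1+n^{-1/3}(2\varepsilon)^{-4}\bigr)^j\le2\varepsilon^{j-1}.\qquad\square$$

List the neighbours of $u$ with multiplicity, $r-1$ for each constraint at $u$. Call $u$ **regular** if, in $H-u$, these neighbours have pairwise distances greater than $2R$ and at most one of them is not tree-like.

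**Lemma 6.** Let $H$ and $H-u$ be nice. There is $\kappa$ with $1\le\kappa\le\log^Cn$, and with $\kappa=1+o(1)$ if $u$ is regular, such that every $f\ge0$ not depending on the spins in $B_H(u)$ satisfies
$$\nu(f)\le\kappa z\,\pi_H(f)+\delta\max f.$$

*Proof.* By pigeonhole, there is $h\in\{1,1+\ell,\dots,1+s\ell\}$ such that $H(u,h)$ and $H(u,h+\ell)$ have the same cycle rank. Let $B\subseteq B_H(u)$ consist of the variables at distance $<h+\ell$ from $u$. Put $w=\nu(F_0\mid\text{spins outside }B)$. By (2), $z\pi_H(f)=\nu(wf)$. So it suffices to prove $w(\tau)\ge1/\kappa$ for each $\tau$ in the support of $\nu$ that is good for $H-u$.

Take a breadth-first spanning tree of the incidence graph of $H(u,h)$. Form a connected sub-instance $K$ from the non-tree edges, the tree paths joining their ends to $u$, the constraints at $u$, and all variables of the constraints so included. It has $O(\log n)$ variables and contains every cycle of $H(u,h+\ell)$.

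The rest of $H(u,h+\ell)$ consists of $O(\log^2n)$ branches. Each branch begins with a constraint $e$ that meets $K$ in a single variable $x\neq u$. The other variables $y$ of $e$ are the roots of disjoint trees $(H-u-x)(y,h')$, where $h'=h+\ell-\operatorname{dist}(u,y)\ge\ell-1$.

Now $w(\tau)$ is the ratio of the averages of $\Lambda_H$ and $\Lambda_{H-u}$ over the spins in $B$. By (∗), absent constraints affect this ratio by a factor $1+o(1)$. By goodness and (H1), averaging out a branch gives a positive constant times $1+O(\varepsilon)$, whatever $\sigma_x$ is. The constant is the same in both averages. Consequently
$$w(\tau)=(1+o(1))\,\langle\psi_K\rangle/\langle\psi_{K-u}\rangle .$$

If $u$ is regular, each component of $K-u$ contains exactly one listed neighbour of $u$, and all but at most one of the components are trees. A tree has average weight $1$ given any one of its spins. Averaging out these trees, and then the star at $u$, gives $\langle\psi_K\rangle=\langle\psi_{K-u}\rangle$.

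In general both averages are positive, since $Z_H>0$. We claim that a positive average weight of an instance of cycle rank at most $s$ lies in $[C^{-s},C^s]$. This gives $\kappa\le\log^Cn$.

To prove the claim, repeatedly average out variables of degree at most one, and discard constraints left with a single variable, which are identically $1$. Then contract chains. By (H1), a chain of $i$ two-variable constraints becomes one constraint $1+\theta^i(k\mathbf 1\{\sigma_x-\sigma_y=b\}-1)$. There remain $O(s)$ variables and constraints. Since $\theta^i\to0$, all their nonzero values lie in a fixed compact subset of $(0,\infty)$. The claim follows. $\square$

## 5. A cavity recursion for resolvent norms

A *form* on $H$ is a finite measure $\mathcal E$ on subsets of $V$. We identify it with the Dirichlet form
$$\mathcal E(\phi)=\sum_I\mathcal E\{I\}\,\pi_H|\phi-E_{B_H(I)}\phi|^2.$$
Write $[I]$ for the unit mass at $I$. With covariances taken under $\pi_H$, define the seminorm
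$$\|f\|_{\mathcal E}^2=\sup_\phi\bigl\{2\operatorname{Re}\operatorname{Cov}(f,\phi)-\operatorname{Var}\phi-\mathcal E(\phi)\bigr\}\le\operatorname{Var}f.$$
This expression is decreasing and convex in $\mathcal E$.

The maximizer is $g=(1+\mathcal L)^{-1}(f-\pi_Hf)$, where $\mathcal L=\sum_I\mathcal E\{I\}(1-E_{B_H(I)})$. The resolvent is a Markov operator, so $|g|\le2\max|f|$. We have $\operatorname{Cov}(f,\phi)=\operatorname{Cov}(g,\phi)+\mathcal E(g,\phi)$, and hence
$$\|f\|_{\mathcal E}^2=\operatorname{Cov}(f,g)=\operatorname{Var}g+\mathcal E(g),\qquad|\operatorname{Cov}(f,\phi)|^2\le\|f\|_{\mathcal E}^2\bigl(\operatorname{Var}\phi+\mathcal E(\phi)\bigr).\tag{6}$$
If $g_i$ is the maximizer for $(f_i,\mathcal E_i)$ and $\mathcal E\ge\sum_im_i\mathcal E_i$, then completing squares gives
$$\Bigl\|\sum_ia_if_i\Bigr\|_{\mathcal E}^2\le\operatorname{Var}\Bigl(\sum_ia_ig_i\Bigr)+\sum_i\frac{|a_i|^2}{m_i}\mathcal E_i(g_i).\tag{7}$$

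For a form $\mathcal F$ on $H-u$, let $\mathcal F^+$ be the form on $H$ obtained by replacing each $I$ by $I\cup\{u\}$.

**Lemma 7.** Let $H$ and $H-u$ be nice, and let $\mathcal F$ have total mass $e^{O(\log^2n)}$. If $|\phi|\le2$ and $\phi$ does not depend on the spins in $B_H(u)$, then
$$\nu|\phi|^2+\mathcal F(\phi)\le\kappa z\bigl(\pi_H|\phi|^2+\mathcal F^+(\phi)\bigr)+n^{-\omega(1)}.$$

*Proof.* The function $\phi_I=E_{B_H(I\cup u)}\phi$ does not depend on the spins in $B_{H-u}(I)$. Conditional expectation is the best $L^2$ approximation, so $\mathcal F(\phi)\le\sum_I\mathcal F\{I\}\,\nu|\phi-\phi_I|^2$. Apply Lemma 6 to $|\phi|^2$ and to each $|\phi-\phi_I|^2$. $\square$

We now define forms that mirror Explore. Let $S=\operatorname{supp}\gamma$. Put $\mathcal E^t_{H,\gamma}=M[S]$ if $t=0$ or $\gamma=0$. Recursively, put
$$\mathcal F^t_{H,u,\gamma}=\sum_{\eta\text{ at }u}2^{|T|}|\xi_T|\,\mathcal E^t_{H-u,\gamma*\eta},$$
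$$\mathcal E^{t+1}_{H,\gamma}=M[S]+\frac1{|S|}\sum_{u\in S}\bigl(\mathcal F^t_{H,u,\gamma}+\mathcal F^t_{H,u,0}\bigr)^+\qquad(\gamma\ne0).$$
These definitions commute with relabelling the variables. For tame $H$ and $t\le L+1$, the bound on $\Gamma$ shows that all masses are $e^{O(\log^2n)}$.

**Proposition 8.** If $C_1$ is large enough, then whenever $|V|>2\sqrt n$ and $u\in V$,
$$\tilde{\mathbb E}\,\|F_0\|^2_{\mathcal F^L_{H,u,0}}\le CM^{-1/3}.$$

*Proof.* Let $b_t(j)\le1$ be the maximum of $\mathbb E_{P_V}\|\chi_\gamma\|^2_{\mathcal E^t_{H,\gamma}}$ over $|V|\ge\sqrt n+t$ and $|\operatorname{supp}\gamma|=j$. Note that $b_t(0)=0$. Put
$$J=\lceil\log^{3/4}n\rceil,\qquad\Theta=\exp(\log^{1/5}n),\qquad\Phi_t=\max_{j<J}\Theta^jb_t(j).$$
Then $\Theta$ exceeds every fixed power of $\log n$, while $\Theta\varepsilon\le1$, $\Theta^J=n^{o(1)}$, and $\varepsilon^{J-1}$ is negligible.

**Step 1: large supports.** If $\mathcal E\ge M[S]$, then
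$$|\operatorname{Cov}(\chi_\gamma-E_{B_H(S)}\chi_\gamma,\phi)|^2\le\mathcal E(\phi)/M.$$
Hence $\|\chi_\gamma\|_{\mathcal E}^2\le2\pi_H|E_{B_H(S)}\chi_\gamma|^2+2/M$. By exchangeability and Lemmas 4 and 5, $b_t(j)\le3/M$ for $J\le j\le(r+1)\log n$. Thus
$$b_t(j)\le\Theta^{-j}\Phi_t+3/M\qquad(0\le j\le(r+1)\log n).\tag{8}$$

**Step 2: deleting a variable.** Fix $t\le L$, $|V|\ge\sqrt n+t+1$, and $\gamma$ with support $S$ of size $1\le j<J$. By convexity, to bound $b_{t+1}(j)$ it suffices to fix $u\in S$ and bound the mean of
$$a=\|\chi_\gamma\|^2_{M[S]+\mathcal F^+},\qquad\text{where }\mathcal F=\mathcal F^t_{H,u,\gamma}+\mathcal F^t_{H,u,0}.$$
Since $a\le1$, Lemma 4 lets us assume, at negligible cost, that $H$ and $H-u$ are nice.

Let $g$ be the maximizer for $a$, and put $\phi=E_{B_H(u)}g$. Every block of the form contains $B_H(u)$, so
$$\pi_H|g-\phi|^2\le1/M,\qquad\pi_H|\phi|^2+\mathcal F^+(\phi)\le a.$$
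Put $F=F_\gamma-\pi_H(\chi_\gamma)F_0$. By (2), $\nu(F)=0$. Now (2), (6) and Lemma 7 give
$$za\le zM^{-1/2}+|\nu(F\bar\phi)|\le zM^{-1/2}+\|F\|_{\mathcal F}\,\bigl(\kappa za+n^{-\omega(1)}\bigr)^{1/2}.$$
By the arithmetic–geometric mean inequality,
$$za\le\kappa\|F\|_{\mathcal F}^2+2zM^{-1/2}+n^{-\omega(1)}.\tag{9}$$

Call a selection *linear* if $T=\{e\}$ and $\eta_e$ has entry $-\gamma_u$ at $u$, entry $\gamma_u$ at one variable $v\notin S$, and zeros elsewhere. Split (1) accordingly as $F_\gamma=F^{\rm lin}+F^{\rm rest}$. From now on, the norms of these two parts refer to $\mathcal F^t_{H,u,\gamma}$, and that of $F_0$ refers to $\mathcal F^t_{H,u,0}$. The triangle inequality and Lemma 6 give
$$\kappa\|F\|_{\mathcal F}^2\le(1+o(1))\|F^{\rm lin}\|^2+\log^Cn\,\Bigl(\mathbf 1_{\rm irr}\|F^{\rm lin}\|^2+\|F^{\rm rest}\|^2+|\pi_H\chi_\gamma|^2\|F_0\|^2\Bigr),\tag{10}$$
where "irr" is the event that $u$ is not regular.

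We bound these terms using (7), with weights $m_\eta=2^{|T|}|\xi_T|$. The key point is that, for fixed $\eta$, the maximizer for $(\chi_{\gamma*\eta},\mathcal E^t_{H-u,\gamma*\eta})$ depends only on $H-u$. Let $\mathbb E_\xi$ average over the constraints at $u$.

**Step 3: the linear part.** For a linear selection $(e,v)$, the vector $\gamma*\eta=\gamma^v$ is $\gamma$ with its entry at $u$ moved to $v$. The coefficient $c_{e,v}$ has modulus $|\theta|$. Let $\mathcal E_v$, $g_v$ and $a_v$ be the form, maximizer and squared norm for $\chi_{\gamma^v}$. Put $\zeta_v=\sum_{e\ni u,v}\xi_ec_{e,v}$. By (7),
$$\|F^{\rm lin}\|^2\le\operatorname{Var}_\nu\Bigl(\sum_v\zeta_vg_v\Bigr)+\frac{\theta^2}2\sum_v\sum_{e\ni u,v}|\xi_e|\,\mathcal E_v(g_v).\tag{11}$$
For $v\ne v'$,
$$\mathbb E_\xi\,\zeta_v\bar\zeta_{v'}=\bar p\sum_{e\ni u,v,v'}c_{e,v}\bar c_{e,v'}=0.$$
Indeed, the sum is empty if $r=2$. If $r\ge3$, shifting the argument $v$ permutes $\Psi$ by (H2), fixes $c_{e,v'}$, and multiplies $c_{e,v}$ by a fixed nontrivial root of unity.

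Since $p\cdot\#\{e\ni u,v\}\le d(r-1)/n$, equations (11) and (6) give $\mathbb E_\xi\|F^{\rm lin}\|^2\le(1+o(1))\frac\lambda n\sum_va_v$. Therefore
$$\tilde{\mathbb E}\|F^{\rm lin}\|^2\le(\lambda+o(1))\,b_t(j).\tag{12}$$

For tame $H$, Cauchy–Schwarz in (11) also gives
$$\|F^{\rm lin}\|^2\le C\log n\sum_va_v\sum_{e\ni u,v}|\xi_e|.$$
Suppose $H-u$ is tame, and prescribe at most one neighbour $v$ of $u$. Irregularity then requires some other listed neighbour to be non-tree-like, or to lie within distance $2R$ of another one. This confines that neighbour to a set of size $O(n^{1/10})$, which costs a factor $O(n^{-9/10})$ in a first-moment count. Hence $\mathbb E_\xi[\mathbf 1_{\rm irr}\sum_{e\ni u,v}|\xi_e|]\le n^{-3/2}$ for every $v$. So the irregular term in (10) contributes $o(1)\,b_t(j)$.

**Step 4: the nonlinear part.** The products $\xi_T$ are orthogonal for distinct $T$, and at most $k^{r|T|}$ selections share a given $T$. Thus (7) gives
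$$\mathbb E_\xi\|F^{\rm rest}\|^2\le\sum_\eta(k^r\bar p)^{|T|}\,\|\chi_{\gamma*\eta}\|^2_{\mathcal E^t_{H-u,\gamma*\eta}},$$
where the sum is over nonlinear selections with $c_{\gamma,\eta}\ne0$. These have $T\ne\emptyset$, because $\gamma_u\ne0$.

List the *slots* $(e,v)$ with $e\in T$ and $v\in e\setminus u$. Call a slot *repeated* if $v$ lies in $S$ or in an earlier slot. Let $y$ be the number of repeated slots, and let $x$ be the number of slots with $\eta_{e,v}\ne0$. Then $\gamma*\eta$ has support of size at least $j-1+x-2y$.

By (H1), each $e\in T$ has a nonzero slot. Moreover, a nonlinear selection with $x=1$ has $y\ge1$. In all cases,
$$|\operatorname{supp}(\gamma*\eta)|\ge j+1-3y.$$

For $i\le\log n$, the sets $T$ of size $i$ with $y$ repeated slots have total weight $\sum_T\bar p^{\,i}\le C^in^{-y/2}/i!$. This is because each repeated slot has $O(\log n)$ possible variables instead of $n$. Sets with $|T|>\log n$ contribute at most $\sum_{i>\log n}C^i/i!$, which is negligible. Using (8) and $\Theta^3n^{-1/2}\le1/2$, we obtain
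$$\tilde{\mathbb E}\|F^{\rm rest}\|^2\le C(\Theta^{-j-1}\Phi_t+1/M).\tag{13}$$

In $F_0$, the term with $T=\emptyset$ is constant, and every other nonzero term has $x\ge2$. The same count gives
$$\tilde{\mathbb E}\|F_0\|^2\le C(\Theta^{-2}\Phi_t+1/M).\tag{14}$$

**Step 5: closing the recursion.** The quantity $\|F_0\|$ does not involve $\gamma$. By exchangeability, in the last term of (10) we may therefore place $S\setminus u$ at random. Lemma 5 and (14) give
$$\tilde{\mathbb E}\bigl[\mathbf 1_{H\text{ nice}}\,|\pi_H\chi_\gamma|^2\|F_0\|^2\bigr]\le C(\varepsilon^{j-1}+\delta)(\Theta^{-2}\Phi_t+1/M)\le C(\Theta^{-j-1}\Phi_t+1/M).$$
Take $\tilde{\mathbb E}$ in (9), use (3), insert the bounds of Steps 3–5, and multiply by $\Theta^j$. Since $\log^Cn/\Theta\to0$,
$$\Phi_{t+1}\le(\lambda+o(1))\Phi_t+n^{o(1)}M^{-1/2},$$
uniformly for $t\le L$. We have $\lambda<1$ and $\Phi_0\le\Theta^J=n^{o(1)}$. So $\Phi_L\le M^{-1/3}$ if $C_1$ is large enough. Now apply (14) with $t=L$. $\square$

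## 6. Proof of Theorem 2

**Aborts due to cycle rank.** Condition on the planted $\sigma$. Reveal potential constraints only as needed to run one call of Explore and to find the constraints meeting its block.

Except with negligible probability, all degrees are at most $\log n$ and every selection has $|T|\le2\log n$. In that case only $n^{o(1)}$ variables are ever seen. A revealed constraint raises the cycle rank only if it contains two previously seen variables, and then by less than $r$.

There are at most $n^{r-3/2}$ queries of this kind, each successful with conditional probability at most $Cp$. So the probability of $\log n$ successes is negligible. Likewise, $G_{m_0}$ has at most $\log n$ constraints except with negligible probability. As there are polynomially many updates, we may ignore these aborts.

**Comparing the dynamics with the forms.** Fix $m>m_0$, and put $H=G_m$, $u=m$ and $\mathcal F=\mathcal F^L_{H,u,0}$. Give a run of $\mathrm{Explore}(H,\mathbf 1_u,L+1)$ the weight $\mathsf w=3M\prod(3\Gamma)$, with one factor for each deleted variable. Induction on the definitions gives
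$$\mathcal F^+\{I\}\le\mathcal E^{L+1}_{H,\mathbf 1_u}\{I\}\le\mathbb E[\mathsf w;\ \text{output}=I\mid H].$$
When Explore deletes a variable, its constraints in the current instance have not yet been examined. So under the planted law each $\Gamma^2$ has bounded conditional mean, and $\mathbb E\mathsf w^2\le9M^2C^{L+1}$. Choose $C_2$ so that $N$ exceeds this bound.

**One insertion.** Let $\mathsf K$ be the transition operator of one random block update. It is an average of orthogonal projections in $L^2(\pi_H)$, and every block contains $B_H(u)$. For $|f|\le1$, put $\phi=E_{B_H(u)}\mathsf K^Nf$. This equals $\mathsf K^Nf$ on the support of $\pi_H$.

If insertion $m$ starts from $\nu=\pi_{H-u}$, then the mean of $f$ at its end is $\nu(\phi)$, counting aborts as zero. The target mean is $\pi_H(f)=\pi_H(\phi)$.

Put $D_I=\pi_H|\phi-E_{B_H(I)}\phi|^2\le1$. By the spectral theorem,
$$\mathbb E[D_I\mid H]=\pi_H\bigl(\bar f\,\mathsf K^{2N}(1-\mathsf K)f\bigr)\le1/N.$$
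Cauchy–Schwarz gives $\mathcal F^+(\phi)\le\omega_H$, where $\omega_H:=(\mathbb E[\mathsf w^2\mid H]/N)^{1/2}$ has planted mean at most $1$.

By (2), $z(\pi_H\phi-\nu\phi)=\nu((F_0-\nu F_0)\phi)$. Let $\mathrm{err}(H)$ be the supremum of $|\pi_H\phi-\nu\phi|$ over $f$. If $H$ and $H-u$ are nice, then (6) and Lemma 7 give
$$z\,\mathrm{err}(H)\le\|F_0\|_{\mathcal F}\,\bigl(\kappa z(1+\omega_H)+1\bigr)^{1/2}.$$
Take $\tilde{\mathbb E}$. By (3), Cauchy–Schwarz, Lemma 4 and Proposition 8,
$$\mathbb E_P\,\mathrm{err}(H)\le M^{-1/6}\log^Cn=n^{-A-2}\log^Cn.$$
Markov kernels contract total variation, so the final error is at most the sum of the errors of the fewer than $n$ insertions. $\square$

## 7. Proof of Theorem 1

Write $P=P_{[n]}$ and $Q=Q_{[n]}$.

**From the posterior to the Gibbs measure.** Write $\Lambda_G=\psi_G\,\Xi_G$, where $\Xi_G$ is the product over absent constraints. If $G$ has at most $dn$ constraints, then
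$$\log\Xi_G=-\bar p\sum_{\text{all }e}(\psi_e-1)+O(1).$$
In (c) and (d) the sum vanishes by (H2). In (a) and (b) it equals $\frac12\theta kn\Delta+O(n)$, where $\Delta=\frac1n\sum_a(n_a-n/k)^2$ and $n_a$ counts the variables of spin $a$. Since $\theta<0$ there, in all cases
$$c\le\Xi_G\le Ce^{C\Delta}.$$

Accepting a sample from $\pi_G$ with probability $c/\Xi_G$ produces exactly $\mu_G$. We have $\mathbb E_P\pi_G(\Delta)\le1$. So, by Markov's and Jensen's inequalities, the acceptance probability is $n^{-o(1)}$ with $P$-probability $1-o(1)$.

Run $n^2$ trials of the sampler of Theorem 2, with exponent $A+4$, and return the first accepted sample. This proves the assertion of Theorem 1 for $G\sim P$.

**From planted to random instances.** For every event $\mathcal B$ and every $t>0$,
$$Q(\mathcal B)\le Q(Z_G<t)+P(\mathcal B)/t.$$
So it remains to show that $1/Z_G$ is bounded in $Q$-probability. We use a truncated second moment, as in [CKM].

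For two configurations $\sigma,\tau$, let $x$ be the largest modulus of a nontrivial Fourier coefficient of the empirical law of the pairs $(\sigma_v,\tau_v)$. Expanding the squares and applying Lemmas 4 and 5 with $j=2$ gives $\mathbb E_P\,\pi_G^{\otimes2}(x^2)\to0$.

Choose $x_n\to0$ slowly, and put $Z'=Z_G\,\pi_G^{\otimes2}(x\le x_n)\le Z_G$. Then $\mathbb E_QZ'\to1$, and
$$\mathbb E_QZ'^2\le\mathbb E_Q[Z_GZ']\le\Bigl\langle\mathbf 1\{x\le x_n\}\exp\Bigl(\bar p\sum_e(\psi_e(\sigma)-1)(\psi_e(\tau)-1)\Bigr)\Bigr\rangle_{\sigma,\tau}.\tag{15}$$

*Model (d).* The sum in (15) is a multiple of the $r$-th elementary symmetric polynomial of the signs $(-1)^{\sigma_v+\tau_v}$. By Newton's identities, the exponent is at most $Cn(x+n^{-1/2})^3$. Since $\sqrt n\,x$ is subgaussian for uniform $\sigma,\tau$, the right side of (15) is at most $1+o(1)$. Hence $Z'\to1$ in $Q$-probability, and $Z_G\ge Z'$, as required.

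*Models (a)–(c).* We use the following result of Coja-Oghlan, Kapetanopoulos and Müller [CKM, Theorems 1.1 and 1.3 and Section 2]; for (b), see also [CEJKK].

> In each of the models (a)–(c) there is a number $d_{\rm cond}$ with these properties.
>
> (i) If $d<d_{\rm cond}$, then $\langle\psi_G\rangle$ converges in distribution to an almost surely positive limit.
>
> (ii) If $d>d_{\rm cond}$, then for some $\epsilon>0$ it is exponentially unlikely that $G$ has $(1+o(1))dn/r$ constraints and $\langle\psi_G\rangle\ge e^{-\epsilon n}$.

Their instances have a Poisson number of constraints, placed on distinct $r$-sets. That law is within $o(1)$ of $Q$ in total variation. On instances with $dn/r+O(n^{2/3})$ constraints on distinct $r$-sets, the two laws agree up to factors $e^{o(n)}$.

We check that $d<d_{\rm cond}$. Let $\mathcal A$ be the event that $G$ is such an instance and that $\langle\psi_G\rangle\ge n^{-2}$. Since $\langle\psi_G\rangle=Z_G\,\pi_G(1/\Xi_G)$ and $P(Z_G<1/n)\le1/n$, we have $P(\mathcal A)\to1$. Hence $\mathbb E_Q[Z'\mathbf 1_{\mathcal A}]\to1$.

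The exponent in (15) is $o(n)$ when $x\le x_n$, so Cauchy–Schwarz gives $Q(\mathcal A)\ge e^{-o(n)}$. By (ii), $d\le d_{\rm cond}$. Applying this to a slightly larger $d<d_{\rm rec}$ makes the inequality strict.

Finally, $Z_G\ge c\langle\psi_G\rangle$ whenever $G$ has at most $dn$ constraints. So (i) shows that $1/Z_G$ is bounded in $Q$-probability. $\square$
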